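\documentclass[12pt,a4paper,reqno]{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\surv}{\mathsf{Surv}}

\title{Local survival in the whole supercritical phase for infections with recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study an infection carried by a Poisson system of independent random walks on $\Z^d$.
It is transmitted instantaneously between particles on the same site, and isolated particles recover at rate $\lambda\in(0,\infty]$.
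Baldasso and Stauffer proved that survival implies local survival when $\lambda$ is small.
We prove this for every $\lambda$ and every density above the critical one.
In the same range, we show that the infection spreads linearly and satisfies the complete convergence theorem.
In dimension one, we show that survival implies local survival at the critical density as well.
\end{abstract}

\section{Introduction}

This paper concerns a version of the model of Kesten and Sidoravicius~\cite{ks} for an infection with recovery in a moving population.
The results available on where a surviving infection is located are perturbative, and our aim is to extend them up to the critical density.

The model is that of Baldasso and Stauffer~\cite{bs}.
Each site of $\Z^d$ initially holds an independent Poisson number of particles with mean $\rho>0$, and one more particle is added at the origin.
The particles perform independent simple random walks with jump rate one.
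At time zero, the infected particles are those at the origin.
A particle catches the infection as soon as it shares a site with an infected one.
An infected particle that is alone on its site recovers at rate $\lambda\in(0,\infty]$, immediately if $\lambda=\infty$, and may be infected again later.
We write $\P_\rho^\lambda$ for the law of the process, $\eta_t(x)$ for the number of particles at $x$ at time $t$, and $\xi_t$ for the set of sites holding infected particles.

The infection \emph{survives} if $\xi_t\neq\emptyset$ for all $t$, and it \emph{survives locally} if $0\in\xi_t$ for arbitrarily large $t$.
The survival probability $\theta(\rho,\lambda)$ is nondecreasing in $\rho$ and nonincreasing in $\lambda$. Set
\begin{equation}
\rho_c(\lambda)=\inf\{\rho>0:\theta(\rho,\lambda)>0\}.
\end{equation}
Baldasso, Hil\'ario and Ornelas~\cite{bho} showed that $0<\rho_c(\lambda)<\infty$ for all $\lambda\in(0,\infty]$.

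The main theorem of~\cite{bs} states that, for each $\rho$ and all sufficiently small $\lambda$, local survival holds almost surely on the event of survival.
Our first result removes the smallness assumption. Throughout, $|x|$ is the $\ell^\infty$ norm.

\begin{teo}\label{t:local}
Let $d\ge1$, $\lambda\in(0,\infty]$ and $\rho>\rho_c(\lambda)$. Then
\begin{equation}\label{eq:local}
\P_\rho^\lambda\big[\text{the infection survives locally}\ \big|\ \text{the infection survives}\big]=1.
\end{equation}
Moreover, there are constants $v,C\in(0,\infty)$ such that, almost surely on survival, for all large $t$ every site $x$ with $|x|\le vt$ is within distance $(\log t)^C$ of $\xi_t$.
\end{teo}

Kesten and Sidoravicius~\cite[Section 1]{ks} also asked about a stronger form of local survival, namely that the probability of the origin being infected at time $t$ stays bounded away from zero.
This is not addressed in~\cite{bs}, even for small $\lambda$.
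Our second result identifies the limit.
Let $\bar\nu$ be the limiting law of $(\eta_t,\xi_t)$ when all particles are initially infected, and let $\nu_\emptyset$ be the law of a Poisson configuration of density $\rho$ with no infection.

\begin{teo}\label{t:convergence}
Let $d\ge1$, $\lambda\in(0,\infty]$ and $\rho>\rho_c(\lambda)$, and write $\theta=\theta(\rho,\lambda)$.
As $t\to\infty$, the law of $(\eta_t,\xi_t)$ converges weakly, in the product topology, to $\theta\bar\nu+(1-\theta)\nu_\emptyset$. Furthermore,
\begin{equation}
\lim_{t\to\infty}\P_\rho^\lambda[0\in\xi_t]=\theta\,\bar\nu[0\in\xi]>0.
\end{equation}
\end{teo}

In dimension one, no density has to be excluded.

\begin{teo}\label{t:line}
If $d=1$, then~\eqref{eq:local} holds whenever $\theta(\rho,\lambda)>0$.
\end{teo}

\begin{remark}
Since $\rho_c(\lambda)\to0$ as $\lambda\to0$ (see~\cite{ks,bho}), Theorem~\ref{t:local} contains the local survival theorem of~\cite{bs}.
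It also upgrades the second theorem of~\cite{bs}, on survival at high density for all $\lambda$, to local survival.
To read it at a fixed density, let $\lambda_c(\rho)=\sup\{\lambda:\theta(\rho,\lambda)>0\}$.
If $\lambda_c$ is left-continuous at $\rho$, then $\lambda<\lambda_c(\rho)$ implies $\rho>\rho_c(\lambda)$.
As $\lambda_c$ is monotone, Theorems~\ref{t:local} and~\ref{t:convergence} hold for all $\lambda<\lambda_c(\rho)$, except possibly for countably many $\rho$.
\end{remark}

\begin{remark}
We do not settle the case $d\ge2$, $\rho=\rho_c(\lambda)$.
We expect extinction there, but our argument gives up a small amount of density each time it restarts the infection.
We also do not treat the variant of~\cite{ks} in which transmission happens only at jump times.
\end{remark}

\bigskip

\noindent\textbf{Overview of the proofs.}
We derive a finite-size criterion from survival alone, as Bezuidenhout and Grimmett~\cite{bg} did for the contact process.
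Their argument repeatedly restarts the process from a small infected region.
Here the particles around such a region are no longer Poisson, because its location depends on them.
We handle this by sprinkling, in the spirit of~\cite{gm}.
Along \emph{every} space-time path of moderate speed, the particles are most of the time dense at all relevant scales.
At such a time three particles may stop and hold the infection while the others mix.
The system then dominates a fresh Poisson system of slightly lower, but still supercritical, density (Section~\ref{sec:restart}).

A second difficulty is that the construction of~\cite{bg} gives no control on the shape of its blocks.
If a block of width $L$ had height larger than $L^2$, particles would diffuse between distant blocks.
We exclude this by a separate induction, which shows that the infection travels distance $L$ within time $L^{3/2}$ (Section~\ref{sec:criterion}).
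In Section~\ref{sec:local} we renormalize and guide the infection along Lipschitz surfaces of good blocks.
Theorem~\ref{t:line} is proved by a planar argument in Section~\ref{sec:line}.

\bigskip

\noindent\textbf{Related works.}
Without recovery, linear growth and a shape theorem are proved in~\cite{ks2,ks3}.
With recovery, the phase transition is established in~\cite{ks} for the jump-time variant, and in~\cite{bho} for the present rule, more generally on zero-range processes.
It is stated without proof in~\cite[Remark 2]{ks} that local survival holds in their variant for $d=1$ and $\lambda<\lambda_c$.
Spread at positive speed for small recovery rates is obtained in~\cite{gs1} and, for Brownian particles, in~\cite{g}.
The model with immunity is studied in~\cite{ds}.

Several of our tools are versions of known ones.
Lemma~\ref{l:speed} counts genealogical paths as in~\cite{ks2}.
Lemma~\ref{l:coupling} is a local mixing estimate of the kind found in~\cite{psss,gs1}.
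Lemma~\ref{l:animals} follows the multi-scale analysis of~\cite{ks2}, with the coarse-graining of lattice animals of~\cite{cggk}.
The surfaces are constructed as in~\cite{ddghs}, and their use for infections goes back to~\cite{gs2,gs1,bs}.
We include the proofs of the versions we need.

\section{Preliminaries}

We first describe the infection in terms of paths, and then collect the estimates on the particle system.
The rate $\lambda$ is fixed and omitted from the notation.
We write $Q_r=\{x\in\Z^d:|x|\le r\}$.
Constants $c,C$ may depend on $d$, $\lambda$ and the densities under consideration.

\subsection{The model}

Let $\mu_x$ be the law of a two-sided walk that is at $x$ at time zero, together with a rate $\lambda$ Poisson process of recovery marks.
For $\lambda=\infty$, every time is a mark.
Under $\PP_\rho$, the particles form a Poisson process with intensity $\rho\sum_x\mu_x$.
Let $\F_t$ be generated by the trajectories and marks up to time $t$.

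The measure $\PP_\rho$ is invariant under translations, lattice symmetries and time reversal.
It is mixing under translations in time and in space, since the intensity of trajectories visiting both a bounded space-time set and a distant translate of it tends to zero.
Increasing events are positively correlated, by the Harris--FKG inequality~\cite[Theorem 20.4]{lp}.
This gives the \emph{square-root trick}: if $m$ increasing events have equal probabilities and their union has probability at least $1-\epsilon$, then each has probability at least $1-\epsilon^{1/m}$.

A site is \emph{open} at time $t$ if it holds at least two particles, or one particle that has no mark at $t$.
An \emph{infection path} is a right-continuous, piecewise constant path $\gamma$ such that $\gamma(t)$ is open at each time $t$ of its domain and each jump of $\gamma$ is the jump of some particle.
Then $\xi_t$ is the set of sites reached at time $t$ by infection paths from $(0,0)$.
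An infection path remains one when particles are added or time is reversed.

By the Mecke formula, $\P_\rho^\lambda$ has density $\eta_0(0)/\rho$ with respect to $\PP_\rho$.
Thus $\PP_\rho$-null events are $\P_\rho^\lambda$-null, and the survival event $\surv$ has positive probability under one measure if and only if it does under the other.
From now on we work without the additional particle.

\begin{lemma}\label{l:speed}
For every integer $r\ge1$, the $\PP_\rho$-probability that an infection path from $(0,0)$ reaches distance $r$ by time one is at most $(2\rho+2)^r/r!$.
\end{lemma}

\begin{proof}
Given such a path, follow the particle that makes its first jump until the last jump of the path made by that particle.
Continue in the same way with the particle making the next jump of the path.
This yields a nearest-neighbor path with at least $r$ jumps, divided into runs of consecutive jumps of one particle, with different runs using different particles.
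There are $2^{r-1}$ ways to divide the first $r$ jumps into runs.
For each of them, the multivariate Mecke formula bounds the expected number of such paths by $(1+\rho)^r$ times the volume of $\{0<t_1<\dots<t_r<1\}$.
\end{proof}

In particular, $\xi_t$ is finite, and on $\surv$ there is an infinite infection path from $(0,0)$.

\begin{lemma}\label{l:three}
Let $r\ge1$ and $x,y\in Q_r$.
Suppose that at time zero $x$ is open and $Q_r$ holds at least three particles.
Choose three of them, as many as possible from $x$.
With probability at least $e^{-Cr^2}$, these particles alone form an infection path along a shortest route from $(x,0)$ to $(y,1/2)$, and all three are at $y$ at time $1/2$.
\end{lemma}

\begin{proof}
If $\lambda<\infty$, we require that the three particles have no marks.
Those at $x$ wait until the others arrive.
The three then cross each edge of the route one at a time, and the path crosses together with the second of them.
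From the moment they have gathered, the site of the path always holds at least two particles.
This prescribes the order of at most $Cr$ jumps.
\end{proof}

\subsection{Mixing of the particles}

A walk moves a distance $r$ within time $t$ with probability at most $Ce^{-cr^2/(r+t)}$.
Hence, for a finite set $A$ and $r\ge1$,
\begin{equation}\label{eq:far}
\PP_\rho\Big[\begin{array}{c}\text{a particle at distance more than $r$ from $A$}\\ \text{at time zero visits $A$ by time $t$}\end{array}\Big]\le C|A|(r+t)^de^{-cr^2/(r+t)}.
\end{equation}

\begin{defn}
An \emph{$\ell$-cube} is a set $\ell i+\{0,\dots,\ell-1\}^d$ with $i\in\Z^d$.
A configuration is \emph{$(\ell,a)$-dense on $A$} if every $\ell$-cube meeting $A$ holds at least $a\ell^d$ particles.
\end{defn}

Under $\PP_\rho$, a given cube violates this condition with probability at most $e^{-(\rho-a)^2\ell^d/(2\rho)}$ when $a<\rho$.

\begin{lemma}\label{l:coupling}
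Fix $\rho>0$. The following holds for all large $\ell$ and all $a\in(0,\rho]$.
Suppose that an $\ell$-cube $B$ holds at least $(a+\ell^{-1/10})\ell^d$ particles at time zero.
Their evolution can be coupled with that of a Poisson system of density $a$ started in $B$ so that, with probability at least $1-e^{-\sqrt\ell}$, from time $\ell^3$ on each Poisson particle shares its trajectory and marks with a distinct given particle.
\end{lemma}

\begin{proof}
For the one-dimensional rate one walk and $|x|\le t/2$, the transition probability is
$(2\pi t)^{-1/2}\exp\{-x^2/(2t)+O(t^{-1/2}+|x|^3/t^2)\}$; see~\cite[Theorem 2.5.6]{ll}.
Take $t=\ell^3$, $x_0\in B$ and $D=x_0+Q_{2t^{3/5}}$.
Since the coordinates of a walk are independent, its kernel satisfies
\[
p_t(x,y)=\big(1+O(\ell^{-1/5})\big)\,p_t(x_0,y),\qquad x\in B,\ y\in D.
\]
A walk from $B$ is outside $D$ at time $t$ with probability at most $Ce^{-c\ell^{3/5}}$.
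Let $m$ be the law $p_t(x_0,\cdot)$ conditioned on $D$.

We may let each given particle, independently with probability $1-C\ell^{-1/5}$, take its position at time $t$ according to $m$.
The Poisson particles in $D$ at time $t$ are dominated by a Poisson number, with mean $a\ell^d(1+C\ell^{-1/5})$, of independent samples from $m$.
By Chernoff's bound, the first number of samples exceeds the second except with probability $Ce^{-c\ell^{4/5}}$.
There is no Poisson particle outside $D$ except with probability $C\ell^de^{-c\ell^{3/5}}$.
Use the same samples for both systems, and let matched particles move together afterwards.
\end{proof}

The next lemma says that no connected set can spend much of its volume where particles are scarce.
Connectivity in $\Z^{d+1}$ always refers to $\ell^\infty$-adjacency.

\begin{lemma}\label{l:animals}
Fix $0<a<\rho$ and an integer $B\ge5$.
Call $(x,t)\in\Z^{d+1}$ \emph{sparse} if $\eta_t$ is not $(\ell,a)$-dense on $x+Q_{\ell^B}$.
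There is $\kappa=\kappa(B,d)\in(0,1)$ such that, for all large $\ell$, all $N\ge1$ and all $z\in\Z^{d+1}$,
\[
\PP_\rho\Big[\begin{array}{c}\text{some connected set $\Gamma\ni z$ with $|\Gamma|\le N$}\\ \text{contains at least $N\ell^{-B}$ sparse points}\end{array}\Big]\le e^{-\ell^{1/5}-N^\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\ell_j=2^j\ell$, $D_j=\ell_j^B$, $a_0=a$ and $a_{j+1}=a_j+2\ell_j^{-1/10}$.
For large $\ell$, all $a_j$ are at most $(a+\rho)/2$.
A \emph{$j$-cell} is a set $\Lambda\times[kD_j,(k+1)D_j)$, where $\Lambda$ is a $D_j$-cube.
Call it \emph{sparse} if, at one of its integer times, the configuration is not $(\ell_j,a_j)$-dense on $\Lambda+Q_{D_j}$.
Call it \emph{primary} if, in addition, $\eta_{(k-1)D_j}$ is $(\ell_{j+1},a_{j+1})$-dense on $\Lambda+Q_{3D_j}$.

A sparse point lies in a sparse $0$-cell.
If a sparse $j$-cell is not primary, then the $(j+1)$-cell containing $\Lambda\times\{(k-1)D_j\}$ is sparse.
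The probability that a given $j$-cell is sparse tends to zero with $j$.
So, almost surely, every sparse point is within distance $D_j$ of a primary $j$-cell for some $j$.

Condition on $\F_{(k-1)D_j}$ and suppose that the additional density condition holds.
By Lemma~\ref{l:coupling} and~\eqref{eq:far}, except with probability $CD_j^de^{-\sqrt{\ell_j}}$, the particles now in $\Lambda+Q_{4D_j}$ dominate a Poisson system of density $a_j+\ell_j^{-1/10}$ on $\Lambda+Q_{2D_j}$ at all times of the cell.
Therefore these particles alone prevent the cell from being sparse, except with probability $p_j=\exp(-\ell_j^{1/3})$.
Cells whose indices are congruent modulo $9$ use either disjoint sets of particles or disjoint time intervals.
Conditioning successively, any $m$ given $j$-cells are all primary with probability at most $p_j^{m/9^{d+1}}$.

Now tile $\Z^{d+1}$ with cubes of side $H_j=\ell_j^{B(d+3)}$.
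The cubes meeting $\Gamma$ and their neighbors form a connected family of at most $N_j=C\lceil N/H_j\rceil$ cubes, which includes the cube of $z$.
There are at most $C^{N_j}$ such families.
Put $m_j=N_j$ if $H_j\le N$, and $m_j=1$ otherwise.
The probability that one of the families contains $m_j$ primary $j$-cells is at most
\[
C^{N_j}\binom{N_jH_j^{d+1}}{m_j}p_j^{m_j/9^{d+1}}\le\exp\big(-\ell_j^{1/4}\lceil N/H_j\rceil\big).
\]
We have $\ell_j^{1/4}\lceil N/H_j\rceil\ge\max\{\ell_j^{1/4},N^{2\kappa}\}$ with $\kappa=1/(8B(d+3))$.
So these probabilities sum to at most $e^{-\ell^{1/5}-N^\kappa}$.
If none of these events occurs, the number of sparse points of $\Gamma$ is at most
\[
\sum_{j:\,H_j\le N}N_j(4D_j)^{d+1}\le CN\sum_{j\ge0}\ell_j^{-2B}<N\ell^{-B}.\qedhere
\]
\end{proof}

\section{Restarting the infection}\label{sec:restart}

In this section we show that a long infection path can be used to start a copy of the process at a lower density.
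Fix $0<\rho_0<\rho$ and put $\delta=(\rho-\rho_0)/4$.
All scales are determined by a large integer $n$:
\begin{equation}
K=2^{2n^4},\qquad R=K^5,\qquad L=K^{50}.
\end{equation}
The notation $o(1)$ refers to $n\to\infty$ and is uniform in configurations, locations and times.
Note that $L^Ce^{-n^5}=o(1)$ for every $C$.

A path starting at an integer time is \emph{steady} if $|\gamma(s)-\gamma(u)|<n^5$ whenever $u$ is an integer, $s\in[u,u+1]$, and both times are in its domain.
Concatenation at integer times preserves this property.
The \emph{source} is the space-time set
\[
S=\{0\}\times\{n^3,\dots,2n^3\}.
\]
By Lemma~\ref{l:speed} and a union bound, with probability $1-o(1)$ all infection paths from $S$ or from $(0,0)$ are steady up to time $L^{8/5}$.
Together with ergodicity under time shifts, this gives, for every fixed $\rho'>\rho_c$,
\begin{equation}\label{eq:source}
\PP_{\rho'}\big[\text{there is a steady infection path from $S$ to time $L^{8/5}$}\big]=1-o(1).
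\end{equation}

\bigskip

\noindent\textbf{Local systems.}
Let $L\le W\le L^2$.
A \emph{local system} consists of independent marked walks started from a deterministic finite configuration in $Q_{6W}$ that is $(K,\rho_0+3\delta)$-dense on $Q_{5W}$.
We denote its law by $\PP$.
A \emph{grid time} is a multiple of $2n^3$.
A site $y$ is \emph{regular} at time $t$ if $\eta_t$ is $(n,\rho_0+\delta)$-dense on $y+Q_{n^{41}}$ and $(n^{10},\rho_0+\delta)$-dense on $y+Q_{2W}$.

Let $\sigma$ be the first integer $t\ge R$ for which there is a steady path $\gamma:[t-R,t]\to Q_W$, not necessarily an infection path, such that $\gamma(s)+e_1$ is regular at fewer than nine tenths of the grid times $s\in[t-R,t)$.
This is a stopping time.

\begin{lemma}\label{l:regular}
For a local system, $\PP[\sigma\le L^{8/5}]=o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:coupling} with $\ell=K$, and by~\eqref{eq:far}, with probability $1-o(1)$ the system dominates a Poisson system of density $\rho_0+2\delta$ on $Q_{4W}\times[K^3,L^{8/5}]$.
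The grid times before $K^3$ are a vanishing fraction of those in an interval of length $R$.
It therefore suffices to count irregular times for the Poisson system.

By a union bound, with probability $1-o(1)$ that system is $(n^{10},\rho_0+\delta)$-dense on $Q_{4W}$ at all integer times up to $L^{8/5}$.
For a steady path of duration $R$, the points $(\gamma(s)+e_1,s)$ with integer $s$ lie in a connected set of size at most $N=2n^5R$.
Apply Lemma~\ref{l:animals} with $\ell=n$ and $B=41$, and take a union bound over the at most $L^C$ starting points.
With probability $1-o(1)$, every such path has fewer than $2Rn^{-36}$ sparse points.
This is a vanishing fraction of its grid times.
\end{proof}

\bigskip

\noindent\textbf{Seeds.}
Fix a set $I\subset Q_W\times\Z_+$ of starting points.
Let $\zeta_t$ be the set of sites reached at time $t$ by steady infection paths that start in $I$ and stay in $Q_W$.
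At a grid time $t$, a site $y$ is \emph{eligible} if it is regular and $y-e_1\in\zeta_t$.

An \emph{attempt} at an eligible $(y,t)$ consists in choosing three particles in $y+Q_n$ as in Lemma~\ref{l:three}, with $x=y-e_1$.
It \emph{succeeds} if they carry the infection to $y$ as in that lemma and then stay at $y$ until time $t+2n^3$, without marks if $\lambda<\infty$.
In that case we call $(y,t)$ a \emph{seed}.
Given $\F_t$, an attempt succeeds with probability at least $q=e^{-Cn^3}$, and its outcome is known at the next grid time.
Observe that $qR/n^3\to\infty$.

Attempts only observe the system and do not alter it.
We make at most one attempt at each grid time $t$, and all choices involved are $\F_t$-measurable.
Write $\PP^{y,t}$ for the law conditioned on $\F_t$ and on the success of the attempt at $(y,t)$.
Under this law, all particles but the chosen three continue as independent marked walks.

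To \emph{search} a set $Z$ during a time interval $J$ means to make an attempt in $Z$ at each grid time of $J$ at which $Z$ has an eligible site, until one succeeds.
Suppose that $\sigma>\sup J$, and that a steady infection path from $I$ inside $Q_W$ stays in $Z-e_1$ during a subinterval of $J$ of length $R$ with integer endpoints.
Then the search either succeeds or makes at least $R/(3n^3)$ attempts.
Consequently, conditionally on the past at the beginning of $J$,
\begin{equation}\label{eq:search}
\PP\big[\sigma>\sup J,\text{ such a path exists, and the search fails}\big]\le(1-q)^{R/(3n^3)}=o(1).
\end{equation}

\begin{lemma}\label{l:restart}
Let $(y,t)$ be a seed, and translate it to $(0,0)$. Set
\[
\mathcal C=\big\{(x,s):n^3\le s\le L^{8/5},\ |x|\le\min\{W,n^5s\}\big\}.
\]
The system with law $\PP^{y,t}$ can be coupled with a Poisson system of density $\rho_0$ so that the following holds with probability $1-o(1)$.
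Every Poisson particle that visits $\mathcal C$ coincides with a distinct particle of the original system, from its first visit or from time $n^{30}$ on, whichever is earlier.
\end{lemma}

On this event, every steady infection path of the Poisson system that starts in $S$, stays in $Q_W$ and ends by time $L^{8/5}$ is an infection path of the original system.
Its starting point is infected by the seed.

\begin{proof}
Discard the three chosen particles.
Subdivide the $n^{10}$-cubes meeting $Q_{n^{40}}$ into $n$-cubes, and apply Lemma~\ref{l:coupling} to each of these.
Apply it with $\ell=n^{10}$ to the other $n^{10}$-cubes meeting $Q_{2W}$.
Regularity provides the required numbers of particles, and the total error is at most $Cn^{40d}e^{-\sqrt n}+CW^de^{-n^5}=o(1)$.
In all remaining cubes, let the Poisson system be independent.

The first group of Poisson particles is matched from time $n^3$ on, and the second from time $n^{30}$ on.
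Up to time $n^{30}$, the region $\mathcal C$ lies in $Q_{n^{35}}$.
By~\eqref{eq:far}, with probability $1-o(1)$ the second group does not enter $Q_{n^{35}}$ by that time, and the remaining particles do not enter $Q_W$ by time $L^{8/5}$.
\end{proof}

\section{A finite-size criterion}\label{sec:criterion}

We use the restart procedure twice.
The first use bounds the time that the infection needs to travel a distance $L$.
The second steers it from a block to the neighboring ones.

\subsection{Superdiffusive spread}

\begin{prop}\label{p:spread}
For every $\rho>\rho_c$, with $\PP_\rho$-probability $1-o(1)$ some steady infection path from $S$ reaches distance $2L$ from the origin by time $L^{3/2}$.
\end{prop}

\begin{proof}
Choose $\rho_0\in(\rho_c,\rho)$, $W=L^2$ and $I=S$.
With probability $1-o(1)$, the particles initially in $Q_{6W}$ form a local system, and we use only these.
Up to time $L^{3/2}$, steady paths from $S$ stay far from the boundary of $Q_W$.
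Fix a multiple $M$ of $20$ so large that $2^{-M/20}\le M^{-3}/4$, and put $t_j=RM^{4j}$.
We prove the following statement by induction on $j$, for all $n$ larger than a constant that does not depend on $j$.

\medskip
\noindent$(\mathrm H_j)$ \emph{Let $(y,t)$ be a seed with $t+2t_j\le L^{3/2}$.
There is a rule for making attempts such that, with $\PP^{y,t}$-probability at least $1-M^{-3}/2$, either $\sigma\le t+2t_j$, or by time $t+2t_j$ the rule has completed a seed $(y',t')$ with $y_1'\ge y_1+M^{3j}$.}
\medskip

Consider first the Poisson system of density $\rho_0$.
Any path has a nonnegative first coordinate at half or more of the grid times in $[2n^3,2n^3+t_j)$, or a nonpositive one at half or more of them.
By~\eqref{eq:source} and the square-root trick, with probability $1-o(1)$ there is a steady infection path from $S$ to time $2n^3+t_j$ of the first kind.

Call a grid time in $t+[2n^3,2n^3+t_j)$ \emph{available} if some site $y'$ with $y'_1\ge y_1+1$ is eligible at that time.
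By Lemma~\ref{l:restart} and the definition of $\sigma$, with $\PP^{y,t}$-probability $1-o(1)$,
\begin{equation}\label{eq:available}
\sigma\le t+2t_j\quad\text{or there are at least $t_j/(6n^3)$ available times.}
\end{equation}
For $j=0$, make an attempt at such a site at each available time, until one succeeds.
This proves $(\mathrm H_0)$.

Let $j\ge1$ and assume $(\mathrm H_{j-1})$.
Again make attempts at the available times, but after each success suspend them and run a \emph{trial}.
A trial applies the rule of $(\mathrm H_{j-1})$ $M^3$ times in succession, each time from the seed last found.
We allot it the time $2M^3t_{j-1}=2t_j/M$.
Given the past, with probability at least $1/2$, either it produces a seed with first coordinate at least $y_1+M^{3j}$ or $\sigma$ occurs before it ends.
We allow at most $M/20$ trials.
All of them end before time $t+2t_j$.

The trials cover at most $t_j/(20n^3)+M$ grid times.
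Thus, if~\eqref{eq:available} holds and the conclusion of $(\mathrm H_j)$ fails, one of two things happens:
\begin{enumerate}[(i)]
\item $M/20$ trials all fail, which has probability at most $2^{-M/20}$;
\item at least $t_j/(10n^3)$ attempts are made outside trials and fewer than $M/20$ of them succeed, which has probability $o(1)$.
\end{enumerate}
The total is at most $2^{-M/20}+o(1)\le M^{-3}/2$, and $(\mathrm H_j)$ follows.

By~\eqref{eq:source}, \eqref{eq:far}, \eqref{eq:search} and Lemma~\ref{l:regular}, with probability $1-o(1)$ a search finds a first seed by time $2R$.
This seed is within distance $2Rn^5+1$ of the origin.
Apply $(\mathrm H_j)$ to it, with the largest $j$ such that $t_j\le L^{3/2}/4$.
For large $n$,
\[
M^{3j}=(t_j/R)^{3/4}\ge\big(L^{7/5}/(4M^4)\big)^{3/4}\ge3L.
\]
Using Lemma~\ref{l:regular} once more, the event in the statement has probability at least $1-M^{-3}/2-o(1)$.
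Since $M$ can be taken arbitrarily large, the proof is complete.
\end{proof}

\subsection{Steering}

The next lemma is the geometric step of~\cite{bg}, with the height of the box now controlled by Proposition~\ref{p:spread}.

\begin{lemma}\label{l:moves}
Let $\rho_0>\rho_c$ and $\epsilon\in(0,1)$.
For all large $n$ there is an integer $T\in[L/n^5,L^{3/2}]$ such that, for all $s\in\{-1,1\}^d$ and $r\in\{1,\dots,d\}$, each of the following events has $\PP_{\rho_0}$-probability at least $1-\epsilon$.
\begin{enumerate}[(a)]
\item Some steady infection path $\gamma$ from $S$ first hits $\{|x|=L\}$ at a time $u\le T$, satisfies $s_r\gamma_r(u)=L$ and $s_i\gamma_i(u)\ge0$ for all $i$, and continues until time $u+2R$.
\item Some steady infection path $\gamma$ from $S$ stays in $Q_L$ until time $T-1$ and satisfies $s_i\gamma_i(\lfloor T/2\rfloor)\ge0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
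Let $A_t$ be the event that a steady infection path from $S$ hits $\{|x|=L\}$ by time $t$ and continues for a further time $2R$.
Let $B_t$ be the event that a steady infection path from $S$ stays in $Q_L$ until time $t$.
Put $\epsilon'=\epsilon^{d2^d}$, and let $T$ be the least integer with $\PP_{\rho_0}[A_T]\ge1-\epsilon'$.

A steady path needs more than time $2R$ to go from distance $L$ to distance $2L$.
Hence Proposition~\ref{p:spread}, applied at density $\rho_0$, gives $T\le L^{3/2}$.
Steadiness also gives $T\ge L/n^5$.
By the minimality of $T$, the Harris--FKG inequality and~\eqref{eq:source},
\[
\epsilon'\,\PP_{\rho_0}[B_{T-1}^c]\le\PP_{\rho_0}[A_{T-1}^c\cap B_{T-1}^c]=o(1).
\]
Finally, $A_T$ is the union of the $d2^d$ events in (a), and $B_{T-1}$ is the union of the $2^d$ events in (b).
The square-root trick concludes the proof.
\end{proof}

\begin{prop}\label{p:block}
Let $\rho>\rho_0>\rho_c$ and $\epsilon\in(0,1)$, and take $W=20L$.
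For all large $n$ there is an integer $\tau\le10dL^{3/2}$, with $\tau\ge R$, for which the following holds.
Consider any local system, any $I\subset Q_{3L}\times\{0\}$ and any $z\in Q_{2L}$.
Let $\mathcal A_z$ be the event that there is a steady infection path $\gamma$ from $I$ to time $\tau+R$ such that
\begin{enumerate}[(i)]
\item $\gamma$ stays in $Q_W$ and $\gamma(\tau)\in z+Q_{3L}$;
\item on $[\tau,\tau+R]$, $\gamma$ is an infection path for the particles that are in $z+Q_{6W}$ at time $\tau$.
\end{enumerate}
Then
\[
\PP\big[\text{there is a steady infection path from $I$ to time $R$, but $\mathcal A_z$ fails}\big]\le\epsilon.
\]
\end{prop}

\begin{proof}
Take $T$ from Lemma~\ref{l:moves} with $\epsilon/(100d)$ in place of $\epsilon$.
Set $\tau=10dT$ and $\Delta=4Rn^5$.
Note that $\Delta=o(L)$, $R=o(T)$ and $\tau+2T\le L^{8/5}$.
By Lemma~\ref{l:regular}, the event $\{\sigma\le L^{8/5}\}$ contributes $o(1)$.

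We start by searching $Q_{4L}$ during $[0,R]$.
By~\eqref{eq:search}, the probability that the path in the statement exists and no seed is found is $o(1)$.
Given a seed $(y,t)$, choose signs with $s_i(z_i-y_i)\ge0$, and let $O=\{x:0\le s_ix_i\le L\text{ for all }i\}$.
We use two kinds of moves.
\begin{itemize}
\item A \emph{side move} in direction $r$ searches the $\Delta$-neighborhood of $y+\{x\in O:s_rx_r=L\}$ during $t+[2n^3,T+2R]$.
\item A \emph{top move} searches the $\Delta$-neighborhood of $y+O$ during $t+\lfloor T/2\rfloor+[0,R]$.
\end{itemize}
By Lemmas~\ref{l:restart} and~\ref{l:moves} and by~\eqref{eq:search}, the $\PP^{y,t}$-probability that a move fails while $\sigma>L^{8/5}$ is at most $\epsilon/(100d)+o(1)$.
The location $y'$ of the new seed satisfies
\[
|y_i'-z_i|\le\max\{|y_i-z_i|,L\}+\Delta\qquad\text{for all }i,
\]
and, after a side move in direction $r$,
\[
|y_r'-z_r|\le\max\{|y_r-z_r|-L,L\}+\Delta.
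\]

The first seed is within distance $6L$ of $z$.
Make five side moves in each direction.
This leads, by time $6dT$, to a seed within distance $L+5d\Delta$ of $z$.
Then make top moves until the time $t$ of the seed is at least $\tau-9T/10$.
Each of them takes a time between $T/3$ and $2T/3$.
Hence at most $30d$ are needed, and the last seed $(y,t)$ satisfies
\[
\tau-9T/10\le t\le\tau-T/5,\qquad|y-z|\le L+35d\Delta\le2L.
\]
All paths used so far stay in $Q_{11L}\subset Q_W$, as was required to apply~\eqref{eq:search}.

Apply Lemma~\ref{l:restart} and Lemma~\ref{l:moves}(b) to the last seed.
Except with probability $\epsilon/(100d)+o(1)$, the Poisson system provides a steady infection path that stays in $y+Q_L$ until time $t+T-1\ge\tau+R$.
This gives (i).
By~\eqref{eq:far}, with probability $1-o(1)$ every Poisson particle that visits $y+Q_L$ during $[\tau,\tau+R]$ is in $y+Q_{2L}$ at time $\tau$.
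Those that meet the path are already matched at time $\tau$, because $\tau\ge t+n^{30}$.
This gives (ii).
The total error is at most $36d\cdot\epsilon/(100d)+o(1)\le\epsilon$.
\end{proof}

\section{Local survival and complete convergence}\label{sec:local}

We now prove Theorems~\ref{t:local} and~\ref{t:convergence}.
Fix $\rho>\rho_0>\rho_c$ and work under $\PP_\rho$, with $\epsilon$, $n$, $W$ and $\tau$ as in Proposition~\ref{p:block}.

\subsection{The Lipschitz surfaces}

We call the elements $(i,k)$ of $\Z^d\times\Z$ \emph{blocks}.
For $k\ge0$, the \emph{particles of $(i,k)$} are those in $Li+Q_{6W}$ at time $k\tau$.
Such a block is
\begin{itemize}
\item \emph{active} if its particles form a steady infection path on $[k\tau,k\tau+R]$ that starts in $\xi_{k\tau}\cap(Li+Q_{3L})$;
\item \emph{thin} if $\eta_{k\tau}$ is not $(K,\rho_0+3\delta)$-dense on $Li+Q_{5W}$;
\item \emph{faulty} if it is active and not thin, but $\mathcal A_{Lj}$ fails for some $j\in Q_2$.
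\end{itemize}
In the last item, $\mathcal A_{Lj}$ refers to the local system formed by the particles of the block, with starting set $\xi_{k\tau}\cap(Li+Q_{3L})$, after translating $(Li,k\tau)$ to the origin.
A block is \emph{bad} if it is thin or faulty, and \emph{good} otherwise.
Blocks with $k<0$ are good.
By the definition of $\mathcal A_z$,
\begin{equation}\label{eq:activation}
\begin{array}{c}
\text{if $(i,k)$ is active and good, then $(i',k+1)$ is active whenever $|i'-i|\le2$,}\\[2pt]
\text{and $\xi_t$ meets $Li+Q_W$ for all $t\in[k\tau,(k+1)\tau]$.}
\end{array}
\end{equation}

An \emph{obstacle} is a finite connected set of blocks at least a third of which are bad.
Let $E$ be the event that $(0,0)$ is active and lies in no obstacle, and let $\kappa=\kappa(150,d)$ be given by Lemma~\ref{l:animals}.

\begin{lemma}\label{l:obstacles}
For every $\alpha>0$, we can choose $\epsilon$ and $n$ so that:
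\begin{enumerate}[(a)]
\item each block lies in an obstacle with probability at most $\alpha$;
\item $\PP_\rho[\surv\setminus E]\le2\alpha$;
\item almost surely there is $N_0<\infty$ such that, for every block $w$, every obstacle containing $w$ has size at most $N_0+\log^{2/\kappa}(2+|w|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\F_{k\tau}$, the block $(i,k)$ is faulty with probability at most $5^d\epsilon$.
This event depends only on $\F_{k\tau}$ and on the evolution of the particles of the block up to time $(k+2)\tau$.
Blocks of the same level at distance at least $241$ have no particles in common.
Hence any $m$ given blocks are all faulty with probability at most $(5^d\epsilon)^{m/241^{d+1}}$.
The probability that some connected set of $N$ blocks containing $w$ has at least $N/6$ faulty blocks is thus at most $(C\epsilon^c)^N$.

If $(i,k)$ is thin, then $(Li,k\tau)$ is sparse in the sense of Lemma~\ref{l:animals} with $\ell=K$, $B=150$ and $a=\rho_0+3\delta$.
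For a connected set of $N$ blocks, the points $(Li,k\tau)$ lie in a connected subset of $\Z^{d+1}$ of size at most $NL^2$.
Since $K^{150}=L^3$, we have $N/6\ge NL^2K^{-150}$, so that lemma bounds the probability of having $N/6$ thin blocks. Altogether,
\[
\PP_\rho[w\text{ lies in an obstacle of size }N]\le(C\epsilon^c)^N+e^{-K^{1/5}-N^\kappa}.
\]
Taking $\epsilon$ small and then $n$ large gives (a), and (c) follows from the Borel--Cantelli lemma.
By Lemma~\ref{l:speed} and~\eqref{eq:far}, the probability that the infection survives and $(0,0)$ is not active is $o(1)$.
This gives (b).
\end{proof}

\begin{lemma}\label{l:cone}
Almost surely on $E$, the following holds for all large $k$ and all $i$ with $|i|\le k/4$.
Some block $(i',k)$ with $|i'-i|\le(\log k)^{3/\kappa}$ is active and good.
If $(i,k)$ lies in no obstacle, then $(i,k)$ itself is active and good.
\end{lemma}

\begin{proof}
Write a block as $(h,b)$, with height $h=i_1$ and base $b=(i_2,\dots,i_d,k)$.
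For $h_0\in\Z$ and $\beta\in\{-1,0,1\}$, consider the plane $f(b)=h_0+\beta k/2$.
Say that a block is \emph{reachable} if it can be reached from the set $\{(h,b):h<f(b)\}$ by zero or more steps of the following kinds:
\[
(h,b)\to(h+1,b)\ \text{ if $(h+1,b)$ is bad},\qquad(h,b)\to(h-1,b')\ \text{ if }|b'-b|\le1.
\]
A step of the first kind increases $h-f(b)$ by one, and a step of the second kind decreases it by at least one half.
Suppose that $(h,b)$ is reachable and $h\ge f(b)$, and take a shortest sequence of steps leading to it.
More than a third of its steps are of the first kind.
The blocks it visits after the initial one thus form an obstacle that contains $(h,b)$ and has size larger than $h-f(b)$.

By Lemma~\ref{l:obstacles}(c), the function $F(b)=1+\max\{h:(h,b)\text{ is reachable}\}$ is finite.
Moreover, for all large $k$ and uniformly in $|h_0|,|b|\le k$,
\begin{equation}\label{eq:height}
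f(b)\le F(b)\le f(b)+(\log k)^{3/\kappa}.
\end{equation}
By construction, every block $(F(b),b)$ is good, and $|F(b)-F(b')|\le1$ when $|b-b'|\le1$.
If $f(b)$ is an integer and $(f(b),b)$ lies in no obstacle, then $F(b)=f(b)$.
By~\eqref{eq:activation}, an active block on the graph of $F$ activates all blocks of the graph at the next level whose bases are adjacent to its own.

Now fix $(i,k)$ as in the statement.
Let $F$ be the function associated with $(h_0,\beta)=(i_1,0)$, and let $F_\pm$ be those associated with $(0,\pm1)$.
Write $b_j=(0,\dots,0,j)$.
On $E$ we have $F_\pm(b_0)=0$, so the blocks $(F_\pm(b_j),b_j)$ are active and good for all $j\ge0$.
For $j_1=\lfloor2k/3\rfloor$ and large $k$, \eqref{eq:height} gives $F_-(b_{j_1})<F(b_{j_1})<F_+(b_{j_1})$.
The differences $F_\pm(b_j)-F(b_j)$ agree at $j=0$ and change by at most two at each step.
So one of them has absolute value at most one at some $j\le j_1$.
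By~\eqref{eq:activation}, the block $(F(b_{j+1}),b_{j+1})$ is then active.

As $k-j-1\ge k/4\ge|i|$, we can move along the graph of $F$ from this block to the one with base $(i_2,\dots,i_d,k)$.
The latter is therefore active and good.
It satisfies the first claim by~\eqref{eq:height}, and it equals $(i,k)$ if $(i,k)$ lies in no obstacle.
\end{proof}

Lemmas~\ref{l:obstacles} and~\ref{l:cone} and~\eqref{eq:activation} have the following consequence.
For every $\alpha>0$ there is $r$, namely $r=W+L$, such that
\begin{equation}\label{eq:tight}
\limsup_{t\to\infty}\PP_\rho\big[\surv,\ \xi_t\cap(x+Q_r)=\emptyset\big]\le3\alpha\qquad\text{for every }x\in\Z^d.
\end{equation}

\subsection{Proofs of the theorems}

We need one more lemma, which connects the infection to sets defined in terms of the future.

\begin{lemma}\label{l:bridge}
For each $t$, let $E_t\subset\surv$ be an event.
Let $G_t$ be a random set of sites that are open at time $t+1$, determined by the trajectories and marks from time $t+1$ on.
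Suppose that for every $\alpha>0$ there is $r$ such that
\[
\limsup_{t\to\infty}\PP_\rho\big[E_t,\ G_t\cap(x+Q_r)=\emptyset\big]\le\alpha\qquad\text{for every }x\in\Z^d.
\]
Then $\PP_\rho[E_t,\ \xi_{t+1}\cap G_t=\emptyset]\to0$.
\end{lemma}

\begin{proof}
Given $r'>r$, call $x$ \emph{ready} if
\begin{enumerate}[(i)]
\item $x+Q_r$ meets both $\xi_t$ and $G_t$;
\item $x+Q_r$ holds at least three particles at time $t$, and also at time $t+1$;
\item every particle that is in $x+Q_r$ at one of these times is in $x+Q_{r'}$ at both.
\end{enumerate}
Fix $\alpha>0$.
By the hypothesis and~\eqref{eq:tight}, we can choose $r$ and then $r'$ so that $\limsup_t\PP_\rho[E_t,\ x\text{ is not ready}]\le\alpha$ for every $x$.
Take $m$ sites $x$ for which the boxes $x+Q_{r'}$ are disjoint.
By Markov's inequality, the probability that $E_t$ occurs and fewer than $m/2$ of them are ready has $\limsup$ at most $2\alpha$.

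Condition on the trajectories and marks of all particles outside the time interval $(t,t+1)$.
This determines $\xi_t$, $G_t$ and the ready sites.
Inside the interval, the particles follow independent bridges with independent marks.
For a ready $x$, choose three particles at time $t$ for a site of $\xi_t\cap(x+Q_r)$, as in Lemma~\ref{l:three}.
Likewise, choose three particles at time $t+1$ for a site of $G_t\cap(x+Q_r)$.

We ask that all of these at most six particles be at $x$ at time $t+1/2$.
We also ask that the first triple make the moves of Lemma~\ref{l:three} before that time, and that the second make the reversed moves after it.
Then $\xi_{t+1}$ meets $G_t$.
The conditional probability of this is at least the probability that free walks make these moves and end at the prescribed positions.
By (iii), it is thus bounded below by some $q'=q'(r')>0$.
Different ready sites use different particles, so
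\[
\limsup_{t\to\infty}\PP_\rho[E_t,\ \xi_{t+1}\cap G_t=\emptyset]\le2\alpha+(1-q')^{m/2}.
\]
Let $m\to\infty$ and then $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Fix $\alpha>0$ and choose the blocks as in Lemma~\ref{l:obstacles}.
By Fatou's lemma, with probability at least $1-\alpha$ there are infinitely many $k$ for which $(0,k)$ lies in no obstacle.
If $E$ also occurs, Lemma~\ref{l:cone} shows that infinitely many of the blocks $(0,k)$ are active and good.
For each such $k$, the box $Q_{3L}$ meets $\xi_{k\tau}$ and holds at least three particles at time $k\tau$.

The last property is $\F_{k\tau}$-measurable.
When it holds, Lemma~\ref{l:three} shows that $0\in\xi_{k\tau+1/2}$ with conditional probability at least $e^{-CL^2}$.
By the conditional Borel--Cantelli lemma, the infection then survives locally almost surely.
So survival without local survival has probability at most $3\alpha$.
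As $\alpha$ is arbitrary, \eqref{eq:local} follows.

For the second statement, fix $\alpha<\PP_\rho[\surv]/2$, so that $\PP_\rho[E]>0$.
Put $v_0=L/(5\tau)$ and $C=4/\kappa$.
By Lemma~\ref{l:cone} and~\eqref{eq:activation}, almost surely on $E$, for all large $t$ every site of $Q_{v_0t}$ is within distance $(\log t)^C$ of $\xi_t$.
Let $G_t$ be the set of sites $x$ such that the infection started from $(x,t+1)$ has the corresponding translated property.
The law of $G_t$ does not depend on $t$.
This set is ergodic under spatial translations and has positive density.
Hence Lemma~\ref{l:bridge} applies with $E_t=\surv$.
Almost surely on survival, $\xi_{t+1}$ meets $G_t$ for some $t$, and the statement follows with $v=v_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:convergence}]
Let $\bar\xi_s$ be the set of sites reached at time $s$ by infection paths starting at arbitrarily early times.
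Then $(\eta_s,\bar\xi_s)$ has law $\bar\nu$.
By time reversal, $\bar\nu[0\in\xi]=\PP_\rho[\surv]>0$.

Fix $y\in\Z^d$ and write $s=2t+1$.
Let $G_t$ be the set of $x$ such that there is an infection path from $(x,t+1)$ to $(y,s)$, and let $E_t=\surv\cap\{y\in\bar\xi_s\}$.
The time reversal of~\eqref{eq:tight} is the hypothesis of Lemma~\ref{l:bridge}.
Therefore
\[
\PP_\rho[\surv,\ y\in\bar\xi_s\setminus\xi_s]\to0\qquad\text{as }s\to\infty.
\]
Reversing time again, $\PP_\rho[y\in\xi_s\setminus\bar\xi_s]\le\PP_\rho[\xi_s\ne\emptyset,\ \surv^c]\to0$.
So, with probability tending to one, $\xi_s$ agrees on any fixed finite set with $\bar\xi_s$ if $\surv$ occurs, and with $\emptyset$ otherwise.
The same holds under $\P_\rho^\lambda$, by absolute continuity.

Finally, let $g$ be a bounded local function.
Mixing under time shifts gives
\[
\mathbf E_\rho\Big[\frac{\eta_0(0)}{\rho}\,\mathbf 1_{\surv}\,g(\eta_s,\bar\xi_s)\Big]\to\theta\,\bar\nu(g),\qquad
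\mathbf E_\rho\Big[\frac{\eta_0(0)}{\rho}\,\mathbf 1_{\surv^c}\,g(\eta_s,\emptyset)\Big]\to(1-\theta)\,\nu_\emptyset(g).
\]
Adding the two limits proves the theorem.
\end{proof}

\section{The one-dimensional case}\label{sec:line}

The argument in this section uses no sprinkling, and so it applies at the critical density.
Almost surely no two particles jump at the same time.
In dimension one, two infection paths that exchange their order must therefore meet, and one can switch from either path to the other where they do.

\begin{proof}[Proof of Theorem~\ref{t:line}]
On $\surv$ there is an infinite infection path $\gamma$ from $(0,0)$.
Either it visits some site at arbitrarily large times, or it tends to $+\infty$ or to $-\infty$.

Suppose that $\gamma$ visits $x$ at arbitrarily large times.
Almost surely $x$ is empty at arbitrarily large times, so $\gamma$ jumps to $x$ infinitely often.
If $\lambda=\infty$, there are at least three particles within distance one of $x$ at each of these jumps.
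Consider the successive stopping times, at least one unit apart, at which a particle jumps to $x$, the site $x$ is infected, and, if $\lambda=\infty$, there are three particles within distance one of $x$.
There are infinitely many of them.
After each one, the origin is infected within time $1/2$ with conditional probability bounded below.
For $\lambda=\infty$ this is Lemma~\ref{l:three}, and for $\lambda<\infty$ a single particle can carry the infection.
The conditional Borel--Cantelli lemma gives local survival.

Suppose now that, with positive probability, some infection path from $(0,0)$ tends to $+\infty$ or to $-\infty$.
By reflection and spatial ergodicity, almost surely there is an infection path that starts at time zero on the right of the origin and tends to $-\infty$, and another that starts on the left and tends to $+\infty$.
If $\gamma$ tends to $+\infty$ or to $-\infty$, it crosses one of these.
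Thus there are infection paths $\gamma^+$ and $\gamma^-$ from $(0,0)$ that tend to $+\infty$ and $-\infty$, respectively.

For large $t$ we have $\gamma^-(t)<0<\gamma^+(t)$, so any infection path from time zero to $(0,t)$ meets $\gamma^+$ or $\gamma^-$.
With $\bar\xi$ as in the proof of Theorem~\ref{t:convergence}, it follows that $0\in\bar\xi_t$ implies $0\in\xi_t$ for all large $t$.
Since $\PP_\rho[0\in\bar\xi_0]=\PP_\rho[\surv]>0$, the ergodic theorem shows that $0\in\bar\xi_t$ for infinitely many integers $t$.
This concludes the proof.
\end{proof}

\end{document}
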